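\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\hs}{\hat\sigma}
\newcommand{\hth}{\hat\theta}
\newcommand{\st}{\operatorname{st}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title[Typical points for smooth families]{Typical points for smooth one-parameter families of interval maps, surface diffeomorphisms and three-dimensional flows}
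\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a $C^\infty$ family $f_a$ of interval maps or of surface diffeomorphisms, and a point $X(a)$ depending smoothly on $a$. We prove that for Lebesgue almost every parameter at which the orbit of $X(a)$ is bounded and
$$
\limsup_{n\to\infty}\frac1n\log\Big|\frac{d}{da}f_a^n(X(a))\Big|>0,
$$
the map $f_a$ has an ergodic SRB measure for which $X(a)$ is typical. The upper limit is then a limit, equal to the positive Lyapunov exponent of this measure. The same holds for flows in dimension three. Nothing is assumed about critical points, recurrence, tangencies or equilibria, and the existence of the measure is part of the conclusion. The result applies to every initial point in the H\'enon family and in the Lorenz equations. It also implies that, for almost every real polynomial, each real Collet--Eckmann critical point with bounded orbit is typical for an absolutely continuous invariant measure.
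\end{abstract}

\maketitle

\section{Introduction}

Let $f_a:M\to M$, $a\in I$, be a $C^\infty$ one-parameter family of maps of a manifold, and let $X:I\to M$ be a $C^\infty$ curve, the \emph{marked point}. It may be a critical value. It may also be a constant, as in the usual bifurcation diagram, where one initial point is iterated for many parameters. Put $x_n(a)=f_a^n(X(a))$. We want to know whether, for almost every chaotic parameter, $X(a)$ is \emph{typical} for a Sinai--Ruelle--Bowen (SRB) measure $\mu_a$ of $f_a$, that is, whether
$$
\frac1n\sum_{j=0}^{n-1}\delta_{x_j(a)}\longrightarrow\mu_a
$$
in the weak-$*$ topology. In dimension one, $\mu_a$ should be an absolutely continuous invariant probability measure (a.c.i.p.). The graph of $X$ is a null set in $I\times M$, so theorems about almost every initial point do not answer this question for a prescribed $X$.

Benedicks and Carleson \cite{bc} obtained typicality of the critical point on a positive measure set of quadratic maps. Schmeling \cite{schmeling} and Bruin \cite{bruin} treated $\beta$-transformations and tent maps. Schnellmann \cite{s1}, whose paper is our starting point, gave a general criterion for piecewise expanding families and marked points. It requires transversality, uniform bounds on the densities, and a monotonicity property of the symbolic dynamics; see also Persson \cite{persson}. Avila and Moreira \cite{am} proved that the critical point is typical for almost every non-regular parameter in non-trivial analytic families of unimodal maps, using the phase-parameter relation available there. Invariance principles in the parameter were obtained in \cite{s2} and \cite{abp}. All these results concern one-dimensional maps whose invariant densities are under quantitative control.

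An ingredient common to these works is that $x_n$ expands the parameter interval. We show that for smooth families this ingredient suffices by itself, and in a very weak form. Call a parameter $a$ \emph{sensitive} if the orbit of $X(a)$ is relatively compact and
$$
\chi_X(a):=\limsup_{n\to\infty}\frac1n\log|x_n'(a)|>0.
$$
For interval maps, surface diffeomorphisms and three-dimensional flows we prove the following.
\begin{center}
\emph{For almost every sensitive $a$, the point $X(a)$ is typical\\ for an ergodic SRB measure.}
\end{center}
The general statement for maps is Theorem~\ref{t.main}. It holds in any dimension, for maps that need not be invertible, under a condition on the second Lyapunov exponent.

When $f_a$ does not depend on $a$, the statement says that almost every point with a positive upper Lyapunov exponent lies in the basin of an SRB measure. For unimodal maps with negative Schwarzian derivative this is due to Keller \cite{keller}; for general smooth interval maps see Delplanque \cite{del}. For $C^\infty$ surface diffeomorphisms it is Burguet's solution \cite{burguet} of a conjecture of Viana \cite{viana}; see also \cite{bcs}, and \cite{bob} for higher dimensions. These results are not used below. For a single map, one constructs an SRB measure and then concludes with a density point argument, since its basin has positive volume. That argument is not available in a family. There is a continuum of measures $\mu_a$, each visible from a single point of the graph of $X$, and nothing is known about their dependence on $a$ or their rates of mixing.

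We describe the proof. Following Yomdin \cite{yomdin}, we cut $I$ into nested windows $J_n(a)$ on which the curves $x_n$ have bounded geometry. Along a subsequence of times, the rescaled curves converge in distribution to a stationary process, and this process yields an SRB measure $\mu_a$. This step is close in spirit to the measured disks of Ben Ovadia and Burguet \cite{bob} and to Furstenberg's CP-processes \cite{furst}.

The main task is to pass from a subsequence to all times. For this we use the Borel--Cantelli lemma twice, in opposite directions. First we fix $a$ and work with the stationary process. By the ergodic theorem, it deviates macroscopically from its mean behavior at only finitely many time scales $2^k$. A finite-time holonomy shows that the probability of such a deviation depends little on the past. Hence these probabilities must be \emph{summable} in $k$, as in Spitzer's theorem for random walks with a finite mean \cite{spitzer}. Next we observe that, for $\delta m$ iterates after time $m$, all parameters in $J_m(a)$ act like $a$ itself. So the same summable sequence bounds the proportion of deviating parameters in $J_m(a)$. The sequence depends on $a$ in an uncontrolled way. This does no harm, because the conditional Borel--Cantelli lemma in the parameter interval only needs summability along the windows of the parameter at hand.

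Sections~\ref{s.families}--\ref{s.paths} contain the general theorem and its proof. Sections~\ref{s.appl} and~\ref{s.flows} contain the proofs of the results stated next. We do not address the question of whether a given family has a positive measure set of sensitive parameters, and we do not treat maps with discontinuities or corners.

\subsection{Interval maps}
In the first result the critical points may be degenerate, flat, or infinite in number.

\begin{Thm}\label{t.interval}
Let $f_a$ be a $C^\infty$ family of maps of an interval or of the circle, and let $X$ be $C^\infty$. For almost every sensitive $a$, the point $X(a)$ is typical for an ergodic a.c.i.p.\ $\mu_a$, and
$$
\lim_{n\to\infty}\frac1n\log|x_n'(a)|=\int\log|f_a'|\,d\mu_a .
$$
\end{Thm}

If the orbit of $X(a)$ avoids the critical points, then
\begin{equation}\label{eq.trans}
\frac{x_n'(a)}{(f_a^n)'(X(a))}=X'(a)+\sum_{j=0}^{n-1}\frac{(\partial_af_a)(x_j(a))}{(f_a^{j+1})'(X(a))}.
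\end{equation}
The usual transversality condition asks that this have a non-zero limit. Under that condition, sensitivity just means that $X(a)$ has a bounded orbit and a positive upper Lyapunov exponent. For polynomials, a theorem of Levin \cite{levin} provides transversality, and we get a statement with no hypothesis on parameter derivatives.

\begin{Thm}\label{t.poly}
For Lebesgue almost every real polynomial $f$ of degree $\ell\ge2$, the following holds. Every real critical point $c$ with bounded orbit and $\liminf\frac1n\log|(f^n)'(f(c))|>0$ is typical for an ergodic a.c.i.p.\ $\mu$, and $\frac1n\log|(f^n)'(f(c))|\to\int\log|f'|\,d\mu$.
\end{Thm}

No condition is imposed on the other critical points of $f$.

\subsection{Surface diffeomorphisms}

\begin{Thm}\label{t.surface}
Let $f_a$ be a $C^\infty$ family of diffeomorphisms of a surface, and let $X$ be $C^\infty$. For almost every sensitive $a$, the point $X(a)$ is typical for an ergodic hyperbolic SRB measure $\mu_a$, and $\frac1n\log|x_n'(a)|$ converges to the positive Lyapunov exponent of $\mu_a$.
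\end{Thm}

Take for instance the H\'enon family $(x,y)\mapsto(1-ax^2+y,bx)$, with any $b\ne0$ and any fixed initial point. For almost every $a$, either the orbit is unbounded, or its $a$-derivative grows subexponentially, or the orbit equidistributes with respect to an SRB measure.

\subsection{Three-dimensional flows}
For a family of flows $\Phi_a^t$ we put $x_t(a)=\Phi_a^t(X(a))$ and define sensitive parameters as before.

\begin{Thm}\label{t.flow}
Let $\Phi_a^t$ be generated by a $C^\infty$ family of vector fields on a three-dimensional manifold, possibly with equilibria, and let $X$ be $C^\infty$. For almost every sensitive $a$, the measures $\frac1t\int_0^t\delta_{x_\tau(a)}\,d\tau$ converge to an ergodic hyperbolic SRB measure $\mu_a$ of the flow, and $\frac1t\log|\partial_ax_t(a)|$ converges to the positive Lyapunov exponent of $\mu_a$.
\end{Thm}

This applies to the Lorenz equations, with any initial condition and with any one of the three coefficients as the parameter. It is not restricted to the region where the attractor is singular hyperbolic.

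\section{Smooth one-parameter families}\label{s.families}

\subsection{Preliminaries}
Let $M$ be a Riemannian manifold without boundary, not necessarily compact, and $I\subset\R$ an interval. We assume that $(a,x)\mapsto f_a(x)$ and $X$ are $C^\infty$. Lebesgue measure on the line is written $|\cdot|$ or $\Leb$. The Lyapunov exponents of a compactly supported ergodic measure, repeated with multiplicity, are $\chi_1\ge\chi_2\ge\dots\ge-\infty$. In dimension one we put $\chi_2=-\infty$.

A $C^1$ curve $\si:[0,1]\to M$ is \emph{unstable} for a map $f$ if there are $C^1$ curves $\si^0=\si,\si^1,\si^2,\dots$ with $f\circ\si^{j+1}=\si^j$ whose lengths tend to zero exponentially fast. An invariant measure $\mu$ with exactly one positive exponent will be called an \emph{SRB measure} if
\begin{equation}\label{eq.srb}
\mu=\int\si_*\Leb\;dP(\si),
\end{equation}
where $P$ is a probability measure on unstable curves satisfying $\si'\ne0$ almost everywhere. In dimension one such a measure is absolutely continuous. If $f$ is a diffeomorphism, then $P$-almost every $\si$ runs inside a Pesin unstable manifold, which is a curve. So $\mu$ vanishes on each Borel set that meets all unstable manifolds in sets of zero length. This is the usual SRB property: the conditional measures on unstable manifolds are absolutely continuous.

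\subsection{Main statement}
We use one condition on a sensitive parameter $a$.
\begin{itemize}
\item[(H)] Every ergodic $f_a$-invariant probability measure of positive entropy which is carried by the $\omega$-limit set of $X(a)$ has $\chi_2<0$.
\end{itemize}

\begin{Thm}\label{t.main}
For almost every sensitive parameter $a$ satisfying {\rm(H)}, there is an ergodic SRB measure $\mu_a$ of $f_a$, with $\chi_1(\mu_a)>0>\chi_2(\mu_a)$, such that $X(a)$ is typical for $\mu_a$ and
$$
\lim_{n\to\infty}\frac1n\log|x_n'(a)|=\chi_1(\mu_a).
$$
\end{Thm}

\begin{Rem}
Neither hypothesis can be omitted. Let $y$ be a point whose empirical measures under the doubling map diverge. For the doubling map and $X\equiv y$, condition (H) holds and the ordinary Lyapunov exponent is positive. For the doubling map of the two-torus and $X(a)=(a,y)$, every parameter is sensitive. In both cases $X(a)$ is never typical.
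\end{Rem}

We make some reductions. It suffices to treat the parameters in a compact subinterval, which we rescale to $[0,1]$, whose marked orbit stays in a given compact set $M_0$ and which satisfy $\chi_X(a)>(\log2)/q$ for a given integer $q$. Embed $M$ in some $\R^d$, and let $\Pi$ be the nearest point projection of a tubular neighborhood onto $M$. Replace $f_a$ by $f_a\circ\Pi$, multiplied by a cutoff function equal to $1$ near $M_0$. For the parameters under consideration this changes neither $x_n(a)$ nor $x_n'(a)$. Measures carried by $M_0$ only acquire additional exponents equal to $-\infty$.

Next replace $f_a$ by $f_a^q$. If $\mu$ is ergodic for $f_a^q$, then $\mu'=\frac1q\sum_{i<q}(f_a^i)_*\mu$ is ergodic for $f_a$. Its entropy and exponents are those of $\mu$ divided by $q$, and points typical for $\mu$ are typical for $\mu'$. If $\mu$ has the form \eqref{eq.srb} with $(f_a^q\circ\si)'\neq0$ almost everywhere, as will be the case, then $\mu'$ has that form too. Finally $1+|x_{n+1}'|\le C(1+|x_n'|)$, so positive growth rates can be computed along multiples of $q$.

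From now on, therefore, $M=\R^d$, $I=[0,1]$, there is a closed ball $\B$ with $f_a(\B)\subset\B$ and $X(a)\in\B$ for all $a$, and we consider parameters with $\chi_X(a)>\log2$.

\subsection{Partitions}\label{ss.part}
Let $F(a,x)=(a,f_a(x))$ and $\gamma_n(a)=(a,x_n(a))$, so that $\gamma_{n+1}=F\circ\gamma_n$. Fix an integer $\La\ge4$ bounding $\|DF\|$ on $I\times\B$, and an integer $r$ with $2^r\ge2\La$. A smooth curve $\gamma:[0,1]\to I\times\B$ is \emph{small} if $\|\gamma'\|\le\vep_0$ and $\|\gamma^{(r)}\|\le\vep_0$ in the supremum norm. By the Landau--Kolmogorov inequality, all its derivatives of order $1,\dots,r$ are then bounded by $C_r\vep_0$. The $r$-th derivative of $F\circ\gamma$ equals $DF\cdot\gamma^{(r)}$ plus terms which are at least quadratic in the derivatives of $\gamma$. So we can fix $\vep_0>0$ such that $C_r\vep_0\le1$ and every small curve satisfies
\begin{equation}\label{eq.yomdin}
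\|(F\circ\gamma)^{(r)}\|\le2\La\vep_0\le2^r\vep_0 .
\end{equation}

For an interval $J$ let $\iota_J:[0,1]\to J$ be the increasing affine parametrization. We define partitions $\cP_n$ of $I$ into intervals, called \emph{windows}, such that $\gamma_n\circ\iota_J$ is small for all $J\in\cP_n$. Their endpoints are disregarded. Let $\cP_0$ be any sufficiently fine finite partition. Call $J\in\cP_n$ \emph{long} if $\|(\gamma_n\circ\iota_J)'\|>\vep_0/\La$. To obtain $\cP_{n+1}$, cut each long window into $\La$ equal parts and each other window into two equal parts. In both cases the new curves are small, by \eqref{eq.yomdin} and $\|DF\|\le\La$.

Let $J_n=J_n(a)$ be the window of $\cP_n$ containing $a$, so $|J_n|\le2^{-n}$. Put
$$
\si_n=x_n\circ\iota_{J_n},\qquad t_n=\iota_{J_n}^{-1}(a),\qquad\theta_n=\iota_{J_{n-1}}^{-1}\circ\iota_{J_n}.
$$
Then $\si_n(t_n)=x_n(a)$ and $\si_n'(t_n)=|J_n|x_n'(a)$. The affine maps $\theta_n$ have slope $1/2$ or $1/\La$ and belong to a finite set $\Theta$. The curves $\si_n$ belong to the compact space $\cS$, the $C^2$ closure of the set of curves $[0,1]\to\B$ whose first three derivatives are bounded by $1$.

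\begin{Lem}\label{l.lln}
Let $Y_n:I\to\R$ be uniformly bounded functions such that the functions $Y_n\circ\iota_J$, $J\in\cP_n$, are uniformly Lipschitz. Let $\bar Y_n(a)$ be the mean of $Y_n$ over $J_n(a)$. Then $\sum_{j<n}(Y_j-\bar Y_j)=o(n)$ almost everywhere.
\end{Lem}

\begin{proof}
Put $D_j=Y_j-\bar Y_j$. On a window of $\cP_{j+l}$, the function $D_{j+l}$ has mean zero and $D_j$ oscillates by at most $C2^{-l}$. Thus $|\int D_jD_{j+l}|\le C2^{-l}$, and $\int(\sum_{j<n}D_j)^2\le Cn$. Chebyshev's inequality and the Borel--Cantelli lemma give the claim when $n$ runs through the squares. This suffices because the $D_j$ are bounded.
\end{proof}

The \emph{steepness} of $\si\in\cS$ at $t$ is $\st(\si,t)=\min\{|\si'(t)|,t,1-t\}$, a $1$-Lipschitz function of $t$. Write $\st_n(a)=\st(\si_n,t_n)$. If $J_n$ is long and $n$ is large, then $\|\si_n'\|\ge\vep_0/(2\La)$. Since $\|\si_n''\|\le1$, it follows that $\int_0^1\st(\si_n,t)\,dt\ge c_0$ for a constant $c_0\in(0,1)$. By Lemma~\ref{l.lln}, for almost every $a$ we have, uniformly in $T\le m$,
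\begin{equation}\label{eq.steep}
\sum_{m\le j<m+T}\st_j(a)\ge c_0\,\#\{m\le j<m+T\ ;\ J_j(a)\text{ is long}\}-o(m).
\end{equation}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

The measure $\mu_a$ is supplied by the following proposition, which is proved in Section~\ref{ss.process} and does not use (H).

\begin{Prop}\label{p.process}
For almost every $a$ with $\chi_X(a)>\log2$ there is a stationary ergodic process $(\hs_n,\hth_n,\hat t_n)_{n\in\mathbb Z}$ with values in $\cS\times\Theta\times[0,1]$ such that the following hold almost surely. Here $\cG_n$ is the $\si$-algebra generated by $(\hs_j,\hth_j)_{j\le n}$.
\begin{itemize}
\item[(a)] $\hs_{n+1}=f_a\circ\hs_n\circ\hth_{n+1}$ and $\hat t_n=\hth_{n+1}(\hat t_{n+1})$.
\item[(b)] Given $\cG_n$, the variable $\hat t_n$ is uniformly distributed on $[0,1]$.
\item[(c)] $(\hs_0,\hat t_0)$ is an accumulation point of the sequence $(\si_n,t_n)$ of $a$.
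\item[(d)] $\frac1n\log|(f_a^n\circ\hs_0)'(\hat t_0)|$ converges to a constant $\la>\log2$.
\end{itemize}
The law $\mu$ of $\hs_0(\hat t_0)$ is $f_a$-invariant and ergodic, has positive entropy, and is of the form \eqref{eq.srb}.
\end{Prop}

By (c), $\mu$ is carried by the $\omega$-limit set of $X(a)$. If $a$ satisfies (H), then $\chi_2(\mu)<0$. By the Oseledets theorem $\la$ is an exponent of $\mu$, so $\la=\chi_1(\mu)$. It remains to prove the two convergence statements.

We first introduce countably many tests for the marked orbits. A \emph{path} is a sequence $z=(y_j,u_j)_{j\ge0}$ in $\B\times\R^d$. We write $v_j=u_j/|u_j|$ and $\rho_j=|u_{j+1}|/|u_j|$. The \emph{marked path} of a parameter $b$ from time $m$ is
$$
z_m(b)=\big(x_{m+j}(b),\,|J_m(b)|\,x_{m+j}'(b)\big)_{j\ge0}.
$$
A \emph{test} consists of two polynomials $\psi_1,\psi_2$ on $\R^d$ with rational coefficients, positive rational numbers $\bar\la,\vep,\beta,c,N,\eta$, a negative power $\delta$ of $2$, and a finite set $Z\subset\mathbb Q^{2d}$. Given a test and a path, put for $i\le j$
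$$
\Delta(i,j)=\max\Big\{\Big|\log\frac{|u_j|}{|u_i|}-(j-i)\bar\la\Big|,\ \Big|\sum_{i\le l<j}\psi_1(y_l)\Big|,\ \Big|\sum_{i\le l<j}\psi_2(y_l)\Big|\Big\},
$$
with $\Delta(i,j)=\infty$ if $u_i$ or $u_j$ vanishes. We use the following terms. None of them is affected if all $u_j$ are multiplied by the same positive number.
\begin{itemize}
\item The path is \emph{$(N',n)$-regular at time $i$} if $\Delta(i,i+j)\le N'+2\vep j$ for all $0\le j\le n$. When no time is mentioned, $i=0$.
\item The time $i$ is \emph{$n$-fine} if the path is $(N+1,n)$-regular at time $i$ and $\dist((y_i,v_i),Z)<2\eta$.
\item The path \emph{passes at scale $T$} if it is $(N+1,3T)$-regular and all but at most $\beta T$ of the times $1\le i\le T$ are $2T$-fine.
\end{itemize}
For $2^k\le m<2^{k+1}$ put $T(m)=\delta2^k$; we only consider $m\ge1/\delta$. We say that $m$ is \emph{good} for $b$ if $\st_m(b)>c$ and the time $0$ is $T(m)$-fine for $z_m(b)$. The set of parameters for which $m$ is good splits into two Borel sets,
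\begin{align*}
A_m&=\{b\ ;\ m\text{ is good for }b,\ z_m(b)\text{ passes at scale }T(m)\},\\
E_m&=\{b\ ;\ m\text{ is good for }b\}\setminus A_m .
\end{align*}
Put $p_m(a)=|E_m\cap J_m(a)|/|J_m(a)|$. The main estimate of the paper is the following.

\begin{Prop}\label{p.main}
Let $a$ be as in Proposition~\ref{p.process} and satisfy {\rm(H)}. Let $\varphi$ be a polynomial with rational coefficients. For every sufficiently small rational $\vep>0$ there is a test, with this $\vep$ and with $\psi_2-\varphi$ constant, such that
\begin{equation}\label{eq.test}
|\bar\la-\la|<\frac\vep2,\qquad\Big|\int\psi_2\,d\mu\Big|<\frac\vep2,\qquad c\le\beta\le\frac{c_0(\la-\log2)}{12\log\La},
\end{equation}
and such that
\begin{equation}\label{eq.summable}
\sum_k\ \max_{2^k\le m<2^{k+1}}p_m(a)<\infty,
\end{equation}
\begin{equation}\label{eq.start}
\limsup_{m\to\infty}\frac{|A_m\cap J_m(a)|}{|J_m(a)|}>0.
\end{equation}
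\end{Prop}

We deduce Theorem~\ref{t.main}. Consider first an arbitrary test. For $R>0$, the set $U_m=\{\sum_{i\le m}p_i/i\le R\}$ is a union of windows of $\cP_m$. Therefore
$$
\int_I\sum_m\frac{1_{E_m}1_{U_m}}m=\int_I\sum_m\frac{p_m1_{U_m}}m\le R .
$$
So almost every $a$ satisfying \eqref{eq.summable} has $\sum_m1_{E_m}(a)/m<\infty$, and hence
\begin{equation}\label{eq.rare}
\#\{m<i\le2m\ ;\ a\in E_i\}=o(m).
\end{equation}
Also, almost every $a$ satisfying \eqref{eq.start} lies in infinitely many $A_m$. This follows from the Lebesgue density theorem, applied to the complements of the sets $\bigcup_{m\ge n}A_m$. There are only countably many tests, so we may discard one null set of parameters outside which these two implications hold for all tests, and \eqref{eq.steep} and Proposition~\ref{p.process} hold as well.

Fix a remaining parameter $a$ satisfying (H), a polynomial $\varphi$, and a small $\vep<(\la-\log2)/9$. Take the test of Proposition~\ref{p.main}. We claim that if $m$ is large and $a\in A_m$, then
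\begin{equation}\label{eq.step}
a\in A_{m'}\quad\text{for some }m'\text{ with }\beta T\le m'-m\le T,\qquad T=T(m).
\end{equation}
Let $l$ be the number of long windows among $J_m,\dots,J_{m+T-1}$. The path $z_m(a)$ is $(N+1,T)$-regular, $|u_0|>c$, and $|J_{m+T}||x_{m+T}'(a)|\le1$. Thus
$$
c\,e^{(\la-3\vep)T-N-1}\le|u_T|\le\frac{|J_m|}{|J_{m+T}|}\le2^T\La^l .
$$
For large $m$ this gives $l\ge(\la-\log2)T/(2\log\La)\ge6\beta T/c_0$. Since $T\ge\delta m/2$ and $c\le\beta$, inequality \eqref{eq.steep} shows that $\st_{m+i}(a)>c$ for at least $4\beta T$ of the times $1\le i\le T$. As $z_m(a)$ passes, at least $3\beta T$ of these times are $2T$-fine. For them $m+i$ is good, because $T(m+i)\le2T$. By \eqref{eq.rare}, at least $2\beta T$ of them satisfy $a\in A_{m+i}$. The largest one gives \eqref{eq.step}.

Since $a$ lies in infinitely many $A_m$, we can start at a large $m_1$ and iterate \eqref{eq.step}. The resulting times $m_1<m_2<\dots$ grow exponentially, and the marked path is regular between consecutive ones. Adding up, we get $\Delta(0,n)\le2\vep n+O(\log n)$ for the path $z_{m_1}(a)$. By \eqref{eq.test},
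$$
\limsup_{n\to\infty}\Big|\frac1n\sum_{j<n}\varphi(x_j(a))-\int\varphi\,d\mu\Big|\le3\vep,\qquad
\limsup_{n\to\infty}\Big|\frac1n\log|x_n'(a)|-\la\Big|\le3\vep .
$$
The measure $\mu$ does not depend on $\varphi$ or $\vep$, and the polynomials $\varphi$ are dense in $C(\B)$. Theorem~\ref{t.main} follows with $\mu_a=\mu$.

\subsection{Proof of Proposition~\ref{p.main}}\label{ss.main}
The parameter $a$ is now fixed, and we write $f=f_a$. For a curve $\si$ in $\B$, the \emph{frozen path} at $t$ is
$$
z(\si,t)=\big(f^j(\si(t)),\,(f^j\circ\si)'(t)\big)_{j\ge0}.
$$
Put $\hat z_n=z(\hs_n,\hat t_n)$. By Proposition~\ref{p.process}(a), $\hat z_n$ is the path $\hat z_0$ read from time $n$ on, up to a positive factor in the $u_j$.

\smallskip\noindent\emph{Choice of the test.}
Let $g_q=\frac1q\log^+\|\wedge^2Df^q\|$. As $q\to\infty$, the integral $\int g_q\,d\mu$ tends to $\max\{\chi_1+\chi_2,0\}$, which is less than $\la$. So we can fix $q$ and a polynomial $g$ with rational coefficients such that $g\ge g_q$ on $\B$ and
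$$
\ka:=\la-\int g\,d\mu\in(0,\la].
$$
Cut an orbit segment into blocks of length $q$ in each of the $q$ possible ways, and average the resulting bounds. This gives
\begin{equation}\label{eq.area}
\|\wedge^2Df^n(x)\|\le C\exp\sum_{j<n}g(f^j(x))\qquad(x\in\B,\ n\ge0).
\end{equation}
Let $\vep<\ka/200$. Subtract a rational constant from $g$ to get $\psi_1$ with $|\int\psi_1\,d\mu|<\vep/2$, and choose $\psi_2,\bar\la,\beta$ as in \eqref{eq.test}. By Proposition~\ref{p.process}(b),(d) and the ergodic theorem, we can choose $c\le\beta$ and $N$ such that the event
$$
\Omega_0=\{\st(\hs_0,\hat t_0)>c\ \text{ and }\ \hat z_0\text{ is }(N,\infty)\text{-regular}\}
$$
has probability greater than $1-\beta/4$. Let $\Sigma$ be the support of the law, conditioned on $\Omega_0$, of the initial pair $(y_0,v_0)$ of $\hat z_0$. Given $\eta$, choose $Z$ at Hausdorff distance less than $\eta$ from $\Sigma$. The numbers $\delta$ and $\eta$ will be fixed below.

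\smallskip\noindent\emph{Four lemmas.}
Two paths $z,\tilde z$ are \emph{$w$-close up to time $n$} if $u_j,\tilde u_j\ne0$ and
$$
|y_j-\tilde y_j|+|v_j-\tilde v_j|+|\rho_j-\tilde\rho_j|\le we^{-\ka j/2}\qquad(0\le j\le n).
$$
The next three lemmas are proved in Section~\ref{s.paths}. Their constants may depend on the choices made so far, but not on $\eta$ or $Z$. The first says that close paths are regular together and cease to be regular together.

\begin{Lem}\label{l.compare}
For each $N'$ there is $C$ with the following property. Let $z$ be $(N',n)$-regular, and let $\tilde z$ be $w$-close to $z$ up to time $n$, where $w\le1/C$. Then $|\Delta(i,j)-\tilde\Delta(i,j)|\le Cw$ for $0\le i\le j\le n$. If moreover $n\ge C$ and $z$ is not $(N',n+1)$-regular, then $\tilde\Delta(0,n+1)>\vep(n+1)$.
\end{Lem}

The second lets us freeze the parameter, and fixes $\delta$.

\begin{Lem}\label{l.freeze}
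If $\delta$ is small enough, the following holds for each $N'$. Let $2^k\le m<2^{k+1}$ and $n\le3T(m)$. Consider either
\begin{itemize}
\item[(a)] the paths $z_m(b)$ and $z(\si_m,t)$, where $b=\iota_{J_m(a)}(t)$, or
\item[(b)] the paths $z(\si,t)$ and $z(\si,t')$, where $\si\in\cS$ and $|t-t'|\le2^{-2^k}$.
\end{itemize}
If one of the two paths is $(N',n)$-regular and has $|u_0|\ge c/2$, then they are $o(1)$-close up to time $n$, uniformly as $k\to\infty$.
\end{Lem}

The third is a finite-time form of the absolute continuity of stable holonomies \cite{pesin}.

\begin{Lem}\label{l.holonomy}
For each $N'$ and $K\ge1$ there is $C$ with the following property. Let $\alpha_0,\alpha_1$ be $C^2$ curves in $\B$, defined on a compact interval $U$, whose first two derivatives are bounded by $K$. Let $0<w\le1/C$ and $T\ge1$. Let $W\subset U$ be a Borel set, and $n:W\to[T,3T]$ an integer valued Borel function. Assume that for each $s\in W$ the path $z(\alpha_0,s)$ is $(N',n(s))$-regular, and that
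$$
\dist(s,\partial U)\ge\frac1K,\quad|\alpha_0'(s)|\ge\frac1K,\quad|\alpha_0(s)-\alpha_1(s)|+|\alpha_0'(s)-\alpha_1'(s)|\le w .
$$
Then there is a measurable set $W'\subset U$ with $|W'|\ge|W|/C$ such that, for each $s'\in W'$, there is $s\in W$ with $|s-s'|\le Cw$ for which $z(\alpha_1,s')$ is $Cw$-close to $z(\alpha_0,s)$ up to time $n(s)$.
\end{Lem}

The fourth lemma concerns the single map $f$. A time $i$ is \emph{perfect} for a path if the path is $(N,\infty)$-regular at time $i$ and $\dist((y_i,v_i),Z)<\eta$. Almost surely on $\Omega_0$, the time $0$ is perfect for $\hat z_0$. A path \emph{deviates at scale $T$} if $\Delta(0,j)>\vep j$ for some $j\in[T,3T]$, or if more than $\beta T/2$ of the times $1\le i\le T$ are not perfect. For $\si\in\cS$, let $\dev_k(\si)$ be the measure of the set of $t\in[0,1]$ such that $z(\si,t')$ deviates at scale $\delta2^k$ for all $t'\in[0,1]$ with $|t'-t|\le2^{-2^k}$.

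\begin{Lem}\label{l.rare}
If $R\subset\cS$ is open and $\PP(\hs_0\in R)>0$, then $\sum_k\inf_{\si\in R}\dev_k(\si)<\infty$.
\end{Lem}

This is proved in Section~\ref{ss.rare}.

\smallskip\noindent\emph{Proof of \eqref{eq.summable}.}
For $\zeta\in Z$, let $R_\zeta$ be the set of $\si\in\cS$ for which there is $\tilde t$ with
\begin{equation}\label{eq.ref}
\st(\si,\tilde t)>c,\qquad\Big|\Big(\si(\tilde t),\frac{\si'(\tilde t)}{|\si'(\tilde t)|}\Big)-\zeta\Big|<\eta .
\end{equation}
This set is open, and $\PP(\hs_0\in R_\zeta)>0$ by the choice of $Z$. In view of Lemma~\ref{l.rare}, it is enough to show that, for large $k$ and $2^k\le m<2^{k+1}$,
\begin{equation}\label{eq.transfer}
p_m(a)\le C'\sum_{\zeta\in Z}\inf_{\si\in R_\zeta}\dev_k(\si),
\end{equation}
with $C'$ independent of $m$.

Put $T=T(m)$ and assume $p_m(a)>0$. For $t\in[0,1]$ write $b=\iota_{J_m(a)}(t)$. By the pigeonhole principle there are $\zeta\in Z$ and a Borel set $W$ of diameter at most $\eta$, with $|W|\ge\eta\,p_m(a)/(2\#Z)$, such that for $t\in W$ we have $b\in E_m$ and the initial pair $(y_0,v_0)$ of $z_m(b)$ is within $2\eta$ of $\zeta$. Let $n(t)$ be the largest $n\le3T$ such that $z_m(b)$ is $(N+1,n)$-regular. Since $m$ is good for $b$, we have $n(t)\ge T$. By Lemmas~\ref{l.freeze}(a) and~\ref{l.compare}, the path $z(\si_m,t)$ is $o(1)$-close to $z_m(b)$ up to time $n(t)$, and it is $(N+2,n(t))$-regular.

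Fix $t_*\in W$. Take any $\si\in R_\zeta$, with $\tilde t$ as in \eqref{eq.ref}. For $|s|\le c^2$ put
$$
\alpha_0(s)=\si_m(t_*+s),\qquad\alpha_1(s)=\si(\tilde t+\vartheta s),\qquad\vartheta=\frac{|\si_m'(t_*)|}{|\si'(\tilde t)|}\in[c,1/c].
$$
At $s=0$ the values of the two curves differ by at most $3\eta$, and so do their derivatives. If $\eta$ is small, Lemma~\ref{l.holonomy} therefore applies to $W-t_*$, with $N'=N+2$, $K=2/c^2$ and $w=10K\eta$. It gives a set of measure at least $|W|/C$ of points $t'$, with $|t'-\tilde t|\le C\eta$, such that $z(\si,t')$ is $C\eta$-close to $z_m(b)$ up to time $n(t)$, for some $t\in W$. Here $C$ does not depend on $\eta$. For small $\eta$ the path $z(\si,t')$ is thus $(N+2,n(t))$-regular, and $|\si'(t')|\ge c/2$. By Lemma~\ref{l.freeze}(b), for large $k$, every path $\tilde z=z(\si,t'')$ with $|t''-t'|\le2^{-2^k}$ is $2C\eta$-close to $z_m(b)$ up to time $n(t)$. We fix $\eta$ so small that all this holds and that Lemma~\ref{l.compare} applies with $N'=N+1$ and $w=2C\eta$.

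Each such $\tilde z$ deviates at scale $T$. If $n(t)<3T$, this is the second part of Lemma~\ref{l.compare}. Suppose $n(t)=3T$. As $b\in E_m$, more than $\beta T$ of the times $1\le i\le T$ are not $2T$-fine for $z_m(b)$. By the first part of Lemma~\ref{l.compare}, a time $i\le T$ which is perfect for $\tilde z$ is $2T$-fine for $z_m(b)$, provided $2Ce^{-\ka i/2}\le1$. This proviso excludes only boundedly many $i$. So for large $k$, more than $\beta T/2$ times are not perfect for $\tilde z$.

We have shown that $\dev_k(\si)\ge|W|/C$ for all $\si\in R_\zeta$, which gives \eqref{eq.transfer}.

\smallskip\noindent\emph{Proof of \eqref{eq.start}.}
By Proposition~\ref{p.process}(b),(c), there are an accumulation point $\si_*$ of the sequence $\si_m$ and a compact set $W$ of positive measure such that, for $t\in W$, we have $\st(\si_*,t)>c$ and the time $0$ is perfect for $z(\si_*,t)$. Let $m\to\infty$ along a sequence with $\si_m\to\si_*$. Apply Lemma~\ref{l.holonomy} with $\alpha_0=\si_*$, $\alpha_1=\si_m$, $n\equiv T(m)$ and $w=o(1)$, and then Lemmas~\ref{l.compare} and~\ref{l.freeze}(a). We obtain a subset of $J_m(a)$, of relative measure at least $|W|/C$, on which $\st_m(b)>c$ and $z_m(b)$ is $o(1)$-close up to time $T(m)$ to some $z(\si_*,t)$ with $t\in W$. By Lemma~\ref{l.compare}, $m$ is good for these $b$. Since $p_m(a)\to0$ by \eqref{eq.summable}, this proves \eqref{eq.start} and Proposition~\ref{p.main}.

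\section{The stationary process}\label{s.process}

\subsection{Proof of Proposition~\ref{p.process}}\label{ss.process}
For each $l\ge0$ choose a countable dense set of continuous functions $Y$ on $(\cS\times\Theta)^{l+1}$. Apply Lemma~\ref{l.lln} to the sequences
\begin{equation}\label{eq.Y}
Y_n=Y(\si_{n-l},\theta_{n-l},\dots,\si_n,\theta_n)\,t_n^{\,i},\qquad i\ge0 .
\end{equation}
This is possible because the first factor is constant on the windows of $\cP_n$. Let $a$ lie outside the resulting null sets and satisfy $\chi_X(a)>\log2$. If $l_n$ of the windows $J_0,\dots,J_{n-1}$ are long, then $|x_n'(a)|\le|J_n|^{-1}\le C2^n\La^{l_n}$. Hence $\limsup l_n/n>0$.

Extend the sequence $(\si_n,\theta_n,t_n)_{n\ge1}$ arbitrarily to a point of the compact space $(\cS\times\Theta\times[0,1])^{\mathbb Z}$. Let $\PP_0$ be a limit of the empirical measures of this point under the shift, along times $n$ at which $l_n/n$ stays bounded away from $0$. Then $\PP_0$ is shift invariant. Properties (a) and (c) hold on its support, the first because the windows shrink to $a$. Property (b) follows from Lemma~\ref{l.lln} for the functions \eqref{eq.Y}. The event $\{\hth_1'=1/\La\}$ has positive probability, and on it $\|\hs_0'\|\ge\vep_0/\La$.

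By (a), $\hat t_n=\lim_l\hth_{n+1}\circ\dots\circ\hth_{n+l}(0)$. So the whole process is a function of $(\hs_n,\hth_n)_{n\in\mathbb Z}$, and shift invariant events belong to $\cG_0$ up to null sets. Consequently (b) holds for almost every ergodic component of $\PP_0$. Let $\PP$ be a component satisfying (a)--(c) and $\PP(\hth_1'=1/\La)>0$.

Write $y_n=\hs_n(\hat t_n)$. By (a), $y_{n+1}=f_a(y_n)$, so $\mu$ is invariant and ergodic. Moreover,
$$
\hs_n'(\hat t_n)=\hth_1'\cdots\hth_n'\;Df_a^n(y_0)\,\hs_0'(\hat t_0).
$$
Thus the event $\{\hs_0'(\hat t_0)=0\}$ is forward invariant. Its probability is less than one by (b), since $\hs_0$ is non-constant with positive probability. By ergodicity its probability is zero. The ergodic theorem, applied to a function that is bounded above, shows that the limit in (d) exists in $[-\infty,\infty)$. Since $\frac1n\log|\hs_n'(\hat t_n)|\to0$ in probability, this limit is $\la=\mathbb E(-\log\hth_1')>\log2$.

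The curves $\si^j=\hs_{-j}\circ\hth_{-j+1}\circ\dots\circ\hth_0$ satisfy $f_a\circ\si^{j+1}=\si^j$ and have length at most $2^{-j}$. So $\hs_0$ is unstable, and (b) gives \eqref{eq.srb}.

Suppose that $\mu$ has zero entropy. Let $Q$ be the partition of $\B$ by a cubic grid, translated so that the $\mu$-measures of the $2^{-j}$-neighborhoods of the faces are summable in $j$. Almost every translate has this property. The process $(Q(y_j))_j$ has zero entropy, so for every $l$ the variable $Q(y_0)$ is a function of $(Q(y_{-j}))_{j\ge l}$. Since $y_{-j}=\si^j(\hat t_0)$, the Borel--Cantelli lemma shows that almost surely $Q(y_{-j})=Q(\si^j(0))$ for all large $j$. The points $\si^j(0)$ are $\cG_0$-measurable, hence so is $Q(y_0)$. As the grid may be arbitrarily fine, $y_0=\hs_0(\hat t_0)$ is $\cG_0$-measurable. This contradicts (b), because $\hs_0$ is not constant. \qed

\subsection{Proof of Lemma~\ref{l.rare}}\label{ss.rare}
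Almost surely, each of the three quantities whose moduli define $\Delta(0,n)$ for $\hat z_0$ equals $hn+o(n)$, for a constant $h$ with $|h|<\vep/2$. Also, the perfect times of $\hat z_0$ have a density, which is greater than $1-\beta/4$. Taking differences, we see that almost surely, for all large $k$,
\begin{equation}\label{eq.nodev}
\text{none of the paths $\hat z_n$, $0\le n\le2^{k+1}$, deviates at scale $\delta2^k$.}
\end{equation}

Let $\nu_k$ be the first $n\in[2^k,2^{k+1}]$ with $\hs_n\in R$, and $\nu_k=2^{k+1}$ if there is none. It is a stopping time for $(\cG_n)$. By the ergodic theorem, almost surely $\hs_{\nu_k}\in R$ for all large $k$. The interval
$$
U_k=\hth_{\nu_k+1}\circ\dots\circ\hth_{3\cdot2^k}([0,1])
$$
has length at most $2^{-2^k}$. Given $\cG_{3\cdot2^k}$, the point $\hat t_{\nu_k}$ is uniformly distributed on $U_k$. Let $D_k$ be the event that $z(\hs_{\nu_k},t)$ deviates at scale $\delta2^k$ for almost every $t\in U_k$. Then $D_k\in\cG_{3\cdot2^k}\subset\cG_{\nu_{k+2}}$. Almost surely on $D_k$ the path $\hat z_{\nu_k}$ deviates, so by \eqref{eq.nodev} only finitely many $D_k$ occur.

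On the other hand, $D_k$ occurs whenever $\hat t_{\nu_k}$ lies in the set whose measure is $\dev_k(\hs_{\nu_k})$. By Proposition~\ref{p.process}(b),
$$
\PP(D_k\mid\cG_{\nu_k})\ge\inf_{\si\in R}\dev_k(\si)\qquad\text{on }\{\hs_{\nu_k}\in R\}.
$$
We now use L\'evy's extension of the Borel--Cantelli lemma \cite[\S12.15]{williams}. It states that if $(\mathcal H_i)$ is a filtration and $B_i\in\mathcal H_{i+1}$, then $\sum_i\PP(B_i\mid\mathcal H_i)<\infty$ almost surely on the event that only finitely many $B_i$ occur. Applying it to the even and to the odd $k$ separately proves the lemma. \qed

\section{Comparing paths}\label{s.paths}

Recall that $200\vep<\ka\le\la$ and $|\bar\la-\la|<\vep/2$. In particular $\bar\la>2\vep$.

\subsection{Proof of Lemma~\ref{l.compare}}
For $j<n$, regularity at the times $j$ and $j+1$ gives $\rho_j\ge e^{-2N'-4\vep j}$. Hence $|\log(\tilde\rho_j/\rho_j)|\le Cwe^{-\ka j/4}$ if $w$ is small. The functions $\psi_1,\psi_2$ are Lipschitz on $\B$. Summing over $j$ proves the first claim.

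For the second claim, note that $\Delta(0,n+1)>2\vep(n+1)$. If $\rho_n\ge e^{-\ka n/4}$, the estimate above also holds for $j=n$, and so $\tilde\Delta(0,n+1)>2\vep(n+1)-Cw$. Otherwise $\tilde\rho_n\le2e^{-\ka n/4}$, and
$$
\log\frac{|\tilde u_{n+1}|}{|\tilde u_0|}-(n+1)\bar\la\le C+2\vep n-\frac{\ka n}4 .
$$
In both cases $\tilde\Delta(0,n+1)>\vep(n+1)$ for large $n$. \qed

\subsection{Proof of Lemma~\ref{l.freeze}}
Let $\tilde z$ be a frozen path with $|\tilde u_0|\le1$. Let $z$ satisfy $y_{j+1}=f_b(y_j)$ and $u_{j+1}=Df_b(y_j)u_j+e_j$. Suppose that $|b-a|$, $|y_0-\tilde y_0|$, $|u_0-\tilde u_0|$ and all $|e_j|$ are at most $w$. Then
\begin{align*}
|y_{j+1}-\tilde y_{j+1}|&\le\La(|y_j-\tilde y_j|+w),\\
|u_{j+1}-\tilde u_{j+1}|&\le\La|u_j-\tilde u_j|+C\La^j(|y_j-\tilde y_j|+w).
\end{align*}
So there is $L>1$, depending only on the family, such that
\begin{equation}\label{eq.gronwall}
|y_j-\tilde y_j|+|u_j-\tilde u_j|\le L^{j+1}w\qquad(j\ge0).
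\end{equation}
In both cases of the lemma this applies with $w=\La2^{-2^k}$. For a marked path, $e_j=|J_m|(\partial_bf_b)(y_j)$. The regular path has $|u_j|\ge ce^{-N'}/2$ for $j\le n$, and a frozen path has $\rho_j\le\La$. Hence, for $j\le n\le3\delta2^k$, the differences in $y_j$, $v_j$ and $\rho_j$ are at most $CL^{3\delta2^k}2^{-2^k}$, once this number is small. It suffices to choose $\delta$ with $(Le^\ka)^{3\delta}<2$. \qed

\subsection{Proof of Lemma~\ref{l.holonomy}}\label{ss.holonomy}
Assume first that $n(s)=n$ is constant. Losing a factor $d$ in the measure of $W$, we may assume that there is a coordinate function $\pi:\R^d\to\R$ such that $|\pi v_n|\ge1/\sqrt d$ for all the paths $z(\alpha_0,s)$, $s\in W$. Put
$$
\Gamma(s,t)=(1-t)\alpha_0(s)+t\alpha_1(s),\qquad G=\pi\circ f^n\circ\Gamma .
$$
We will slide points along the level curves of $G$. Fix $s_0\in W$, and let $s(t)$ solve $s'=-\partial_tG/\partial_sG$ with $s(0)=s_0$. Let $z^t=(y_j^t,u_j^t)$ be the frozen path of the curve $\Gamma(\cdot,t)$ at $s(t)$. Consider an interval $[0,t_1]\subset[0,1]$ on which the solution exists and
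\begin{equation}\label{eq.boot}
|s(t)-s_0|\le\sqrt w,\qquad z^t\text{ is }(N'+1,n)\text{-regular},\qquad|\pi v_n^t|\ge\frac1{2\sqrt d}.
\end{equation}
For small $w$ we then have $|\partial_t\Gamma|\le Cw$ and $1/(2K)\le|u_0^t|\le K$ along the solution. By regularity and \eqref{eq.area}, for $0\le i\le j\le n$,
\begin{equation}\label{eq.rates}
\begin{gathered}
C^{-1}e^{(\la-3\vep)j}\le|u_j^t|\le Ce^{(\la+3\vep)j},\\
\|\wedge^2Df^{j-i}(y_i^t)\|\le Ce^{(\la-\ka)(j-i)+5\vep j}.
\end{gathered}
\end{equation}

We first estimate the positions. Let $\xi_j=dy_j^t/dt$. Then $\xi_{j+1}=Df(y_j^t)\xi_j$, $\xi_0=\partial_t\Gamma+s'u_0^t$, and $\pi\xi_n=0$. Write $\xi_j=h_ju_j^t+\xi_j^\perp$ with $\xi_j^\perp$ orthogonal to $u_j^t$. Since $|u_0^t\wedge\xi_0|\le Cw$, the bounds \eqref{eq.rates} give
$$
|\xi_j^\perp|=\frac{|u_j^t\wedge\xi_j|}{|u_j^t|}\le Cwe^{-(\ka-8\vep)j}.
$$
The vector $(h_{j+1}-h_j)u_{j+1}^t$ is an orthogonal projection of $Df(y_j^t)\xi_j^\perp$. Also, $\pi\xi_n=0$ implies $|h_n||u_n^t|\le2\sqrt d\,|\xi_n^\perp|$. Summing backwards from $n$, we get $|h_j|\le Cwe^{-(\la+\ka-11\vep)j}$, and hence $|\xi_j|\le Cwe^{-(\ka-14\vep)j}$. In particular $|s'|\le Cw$. Integration in $t$ yields
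\begin{equation}\label{eq.pos}
|s(t)-s_0|+|u_0^t-u_0^0|\le Cw,\qquad|y_j^t-y_j^0|\le Cwe^{-(\ka-14\vep)j}.
\end{equation}

We turn to the directions. The bivectors $\omega_j=u_j^0\wedge u_j^t$ satisfy $|\omega_0|\le Cw$ and
$$
\omega_{j+1}=\wedge^2Df(y_j^0)\,\omega_j+u_{j+1}^0\wedge\big(Df(y_j^t)-Df(y_j^0)\big)u_j^t .
$$
The last term has norm at most $Cwe^{(2\la-\ka+20\vep)j}$. Therefore
\begin{equation}\label{eq.wedge}
|\omega_j|\le Cw\sum_{i\le j}e^{(\la-\ka)(j-i)+5\vep j}e^{(2\la-\ka+20\vep)i}\le Cwe^{(2\la-\ka+25\vep)j},
\end{equation}
and $|v_j^0\wedge v_j^t|\le Cwe^{-(\ka-31\vep)j}$. Since $v_j^t$ is continuous in $t$, a bound of the same form holds for $|v_j^t-v_j^0|$. On frozen paths, $\rho_j=|Df(y_j)v_j|$ is a Lipschitz function of $(y_j,v_j)$. Altogether,
\begin{equation}\label{eq.close}
|y_j^t-y_j^0|+|v_j^t-v_j^0|+|\rho_j^t-\rho_j^0|\le Cwe^{-2\ka j/3}\qquad(0\le j\le n).
\end{equation}

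By \eqref{eq.pos}, \eqref{eq.close} and Lemma~\ref{l.compare}, the three conditions in \eqref{eq.boot} hold with strict inequalities if $w$ is small. The threshold for $w$ does not depend on $n$. Under these conditions $\partial_sG=\pi u_n^t$ stays away from $0$. Hence the solution extends to $[0,1]$, and \eqref{eq.pos} and \eqref{eq.close} hold for $t=1$.

The map $H:s_0\mapsto s(1)$ is the time-one map of a $C^1$ differential equation. So it is injective and $C^1$ on an open set containing $W$. From $G(H(s),1)=G(s,0)$ we get $H'=\pi u_n^0/\pi u_n^1$. By \eqref{eq.boot} and Lemma~\ref{l.compare}, $|H'|\ge1/C$ on $W$. Thus $W'=H(W)$ has the required properties.

Now let $n(s)$ vary. Fix a small $\vep'>0$. Losing a factor depending only on $\vep'$ in the measure of $W$, we may assume that $n\le n(s)\le(1+\vep')n$ on $W$, for some integer $n$. Apply the construction above with this $n$, and rescale the paths $z^0,z^1$ so that $|u_n^0|=|u_n^1|=1$. For $n\le j\le n(s)$, regularity gives $|u_j^0|\ge C^{-1}e^{-4\vep j}$. By \eqref{eq.close} and by \eqref{eq.gronwall}, started at time $n$, the differences in $y_j$, $v_j$ and $\rho_j$ are at most $CwL^{j-n}e^{4\vep j-2\ka n/3}$. This is at most $Cwe^{-\ka j/2}$ if $\vep'$ is small in terms of $L$ and $\ka$. \qed

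\section{Interval maps and surface diffeomorphisms}\label{s.appl}

\subsection{Proof of Theorems~\ref{t.interval} and~\ref{t.surface}}
A smooth family of maps of an interval with endpoints extends smoothly beyond them. In dimension one condition (H) always holds, and $\chi_1(\mu)=\int\log|f_a'|\,d\mu$. So Theorem~\ref{t.interval} is a special case of Theorem~\ref{t.main}.

Ruelle's inequality \cite{ruelle} bounds the entropy of an ergodic measure by the sum of its positive exponents. Applied to $f_a^{-1}$, it shows that an ergodic measure of positive entropy for a surface diffeomorphism has $\chi_2<0$. So (H) holds again, and Theorem~\ref{t.surface} follows.

\begin{Rem}
Condition (H) also holds, in any dimension and without invertibility, if $\|\wedge^2Df_a\|\le1$. Indeed, then $\chi_1+\chi_2\le0$, while positive entropy forces $\chi_1>0$.
\end{Rem}

\subsection{Proof of Theorem~\ref{t.poly}}
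Almost every polynomial has only simple critical points, and these depend locally analytically on the coefficients. We use the following case of Levin's theorem \cite[Section~2.2]{levin}. Let $f$ be a monic centered polynomial of degree $\ell$ with simple critical points. Let $c$ be a critical point with bounded orbit and $\sum_n|(f^n)'(f(c))|^{-1}<\infty$. Then there is a complex polynomial $u$ of degree at most $\ell-2$ such that
$$
\sum_{n\ge0}\frac{u(f^n(c))}{(f^n)'(f(c))}\ne0 .
$$
By an affine change of variable the same holds without the normalization of $f$. By linearity we may take $u(x)=x^i$ for some $i$.

Let $f$ and $c$ satisfy the hypotheses of Theorem~\ref{t.poly}, and consider the family $f+ax^i$, marked by the continuation of the critical value $f(c)$. At $a=0$ the right-hand side of \eqref{eq.trans} converges to the sum above. Hence $a=0$ is sensitive, and $|x_n'(0)|$ is comparable to $|(f^n)'(f(c))|$ for large $n$. So, for a local branch of $c$, the polynomials violating the conclusion form finitely many Borel sets, indexed by $i$. By Theorem~\ref{t.interval}, the $i$-th set meets every line in the direction $x^i$ in a null set. Fubini's theorem completes the proof. \qed

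\section{Three-dimensional flows}\label{s.flows}

We prove Theorem~\ref{t.flow}. The time-one map of a flow does not satisfy (H), because the flow direction has exponent zero. The remedy is to allow a small time shift in the holonomy.

Let $V_a$ be the vector field. In the reductions of Section~\ref{s.families}, extend it by $V_a(\Pi x)-(x-\Pi x)$, multiply by a cutoff function, and rescale time by $q$. The additional exponents are negative. Take $\B$ containing the supports, and put $f_a=\Phi_a^1$. Section~\ref{ss.part} and Proposition~\ref{p.process} apply without change. Fix $a$ as in that proposition, and omit it from the notation.

The measure $\bar\mu=\int_0^1\Phi^\tau_*\mu\,d\tau$ is ergodic for the flow, has positive entropy, and is of the form \eqref{eq.srb}. It gives no mass to the equilibria, so one exponent is zero. By Ruelle's inequality for the flow on $M$ and for its inverse, the exponents satisfy $\la=\chi_1>\chi_2=0>\chi_3$. Hence $\bar\mu$ is a hyperbolic SRB measure. We now adapt the proof of convergence.

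\subsection{Tests}
We have $\chi_1+\chi_2=\la$ and $\chi_1+\chi_2+\chi_3<\la$. Argue as for \eqref{eq.area}, and average the resulting bound over the starting points $\Phi^\tau x$, $0\le\tau\le1$. This gives $\ka\in(0,\la)$ and rational polynomials $g^{(2)},g^{(3)}$ such that
\begin{gather*}
\|\wedge^iDf^n(x)\|\le C\exp\int_0^ng^{(i)}(\Phi^\tau x)\,d\tau\qquad(i=2,3),\\
\int g^{(2)}d\bar\mu\le2\la-\ka,\qquad\int g^{(3)}d\bar\mu\le\la-\ka .
\end{gather*}
A test now contains three polynomials $\psi$. We obtain them from $g^{(2)},g^{(3)},\varphi$ by subtracting rational constants so that $|\int\psi\,d\bar\mu|<\vep/2$.

Each path carries its parameter $b$, with $b=a$ for frozen paths, and we add $|b-\tilde b|$ to the left-hand side in the definition of closeness. In the definition of $\Delta(i,j)$ we replace $\psi(y_l)$ by $\int_0^1\psi(\Phi_b^\tau y_l)\,d\tau$, and we include in the maximum the further term
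\begin{equation}\label{eq.angle}
\big|\log|v_j\wedge V_b(y_j)|\big| .
\end{equation}
The sets $A_m$ and $E_m$ still depend only on the test.

On frozen paths, \eqref{eq.angle} changes by a bounded amount in each step, since $f$ is a diffeomorphism preserving $V$. On $\hat z_0$ it is almost surely finite, because $\la>0$. Being stationary with bounded increments, it is $o(j)$ there.

Lemma~\ref{l.freeze} is unchanged. The first part of Lemma~\ref{l.compare} persists, because regularity gives
\begin{equation}\label{eq.transv}
|v_j\wedge V_b(y_j)|\ge C^{-1}e^{-2\vep j}\qquad(j\le n).
\end{equation}
The second part is used only when $z$ is a marked path, $\tilde z$ is frozen, and $n<3T(m)$. In that case the error $e_n=O(2^{-m})$ is negligible compared with $|u_n\wedge V_b(y_n)|$. So \eqref{eq.angle} changes boundedly from $n$ to $n+1$ on both paths. A failure of regularity caused by this term therefore gives $\tilde\Delta(0,n+1)\ge2\vep n-C$, as required.

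For a frozen path $z$, let $\Phi^\tau z$ be the frozen path starting from $(\Phi^\tau y_0,D\Phi^\tau u_0)$. For $|\tau|\le2$, passing from $z$ to $\Phi^\tau z$ changes all pairs $(y_j,v_j)$ and all numbers $\Delta(i,j)$ by at most $C|\tau|$. This is the reason for using integrals in $\Delta$.

\subsection{Holonomy}
Lemma~\ref{l.holonomy} holds with $z(\alpha_1,s')$ replaced, in its conclusion, by $\Phi^\tau z(\alpha_1,s')$ for some rational $\tau$ with $|\tau|\le Cw$.

To see this for constant $n$, put $\Gamma(s,\tau,t)=\Phi^\tau((1-t)\alpha_0(s)+t\alpha_1(s))$. The starting points are now $(s_0,\tau_0)\in W\times[-w,w]$, and their paths are $(N'+1,n)$-regular. Write $V_j=V(y_j)$. After passing to a subset of comparable area, there is a coordinate projection $\pi:\R^d\to\R^2$ which multiplies areas in the plane spanned by $u_n,V_n$ by at least $1/d$. Follow the level curves $(s(t),\tau(t))$ of $G=\pi\circ f^n\circ\Gamma$. In place of \eqref{eq.boot}, assume that $|s(t)-s_0|+|\tau(t)-\tau_0|\le\sqrt w$, that $z^t$ is $(N'+2,n)$-regular, and that the area factor is at least $1/(2d)$.

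Decompose $\xi_j=h_ju_j+h_j^*V_j+\xi_j^\perp$, with $\xi_j^\perp$ orthogonal to $u_j$ and $V_j$. The bound for $\wedge^3Df^j$ and \eqref{eq.transv} give
$$
|\xi_j^\perp|=\frac{|u_j\wedge V_j\wedge\xi_j|}{|u_j\wedge V_j|}\le Cwe^{-(\ka-10\vep)j}.
$$
By \eqref{eq.transv}, every vector $p=hu_j+h^*V_j$ satisfies $|h||u_j|+|h^*|\le Ce^{2\vep j}|p|$. Apply this to the vectors
$$
(h_{j+1}-h_j)u_{j+1}+(h_{j+1}^*-h_j^*)V_{j+1},
$$
which are orthogonal projections of $Df(y_j)\xi_j^\perp$, and to $h_nu_n+h_n^*V_n$, whose norm is at most $C|\xi_n^\perp|$ because $\pi\xi_n=0$. Summing backwards gives $|\xi_j|\le Cwe^{-(\ka-18\vep)j}$, and in particular $|s'|+|\tau'|\le Cw$.

The estimate \eqref{eq.wedge} becomes
$$
|\omega_j|\le Cw\sum_{i\le j}e^{(2\la-\ka)(j-i)+5\vep j}e^{(2\la-\ka+24\vep)i}\le Cwe^{(2\la-\ka+29\vep)j}.
$$
Hence $|v_j^t-v_j^0|\le Cwe^{-(\ka-35\vep)j}$, and \eqref{eq.close} holds again. By \eqref{eq.close} and \eqref{eq.transv}, the plane spanned by $u_n,V_n$ moves by at most $Cw$. So the three assumptions hold strictly, and the level curves reach $t=1$.

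The map $(s_0,\tau_0)\mapsto(s(1),\tau(1))$ is injective. Its Jacobian is the ratio of the values of $\pi u_n\wedge\pi V_n$ at $t=0$ and $t=1$, which has modulus at least $1/C$. The image therefore has area at least $w|W|/C$. It lies in the strip $|\tau|\le Cw$, so its projection $W'$ to the $s$-axis has measure at least $|W|/C$. Applying $\Phi^{-\tau_0}$ to both paths gives the asserted closeness. A variable $n(s)$ is handled as in Section~\ref{ss.holonomy}. Finally, $\tau$ can be made rational by a small perturbation, since only finitely many times are involved.

\subsection{Conclusion of the proof}
In the event $\Omega_0$, require that all paths $\Phi^\tau\hat z_0$, $0\le\tau\le1$, be $(N,\infty)$-regular. Choose $c$ and $N$ so that $\PP(\Omega_0)>1-\beta/12$. Choose $Z$ at Hausdorff distance less than $\eta$ from $\bigcup_{0\le\tau\le1}\Phi^\tau\Sigma$, where the flow acts on pairs $(y,v)$ in the natural way. Each $\zeta\in Z$ is then within $\eta$ of $\Phi^{\tau_\zeta}\Sigma$ for some $\tau_\zeta\in[0,1]$.

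Say now that a frozen path $z$ deviates if $\Phi^\tau z$ deviates in the former sense for some rational $\tau\in[-1,2]$. If $\Omega_0$ occurs at the times $i-1$, $i$ and $i+1$, then $i$ is perfect for all these shifts of $\hat z_0$. The times $i$ with this property have density greater than $1-\beta/4$, and the shifts change $\Delta$ by a bounded amount. Hence \eqref{eq.nodev} still holds, and with it Lemma~\ref{l.rare}.

In the proof of \eqref{eq.summable}, impose the second condition in \eqref{eq.ref} on the curve $\Phi^{\tau_\zeta}\circ\si$, and use this curve to define $\vartheta$ and $\alpha_1$. This changes $K$ and the length of the $s$-interval by bounded factors. The argument then shows that $\Phi^{\tau}z(\si,t'')$ deviates in the former sense, for a rational $\tau=\tau_\zeta+O(\eta)$. So \eqref{eq.transfer} holds. In the proof of \eqref{eq.start} the time shift is $O(w)=o(1)$. It changes $\Delta$ and $(y_0,v_0)$ by $o(1)$, so $m$ is still good for the parameters found there.

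Thus Proposition~\ref{p.main} holds with $\bar\mu$ in place of $\mu$. The argument following its statement gives $\frac1n\int_0^n\varphi(x_\tau(a))\,d\tau\to\int\varphi\,d\bar\mu$ and $\frac1n\log|x_n'(a)|\to\la$ for almost every sensitive $a$. Passing from integer to real times is immediate, and Theorem~\ref{t.flow} is proved. \qed

\begin{thebibliography}{99}

\bibitem{abp} M. Aspenberg, V. Baladi and T. Persson, \emph{A parameter ASIP for the quadratic family}, arXiv:2212.12202.

\bibitem{am} A. Avila and C. G. Moreira, \emph{Statistical properties of unimodal maps: physical measures, periodic orbits and pathological laminations}, Publ. Math. IH\'ES \textbf{101} (2005), 1--67.

\bibitem{bob} S. Ben Ovadia and D. Burguet, \emph{Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms}, arXiv:2506.18238.

\bibitem{bc} M. Benedicks and L. Carleson, \emph{On iterations of $1-ax^2$ on $(-1,1)$}, Ann. of Math. \textbf{122} (1985), 1--25.

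\bibitem{bruin} H. Bruin, \emph{For almost every tent map, the turning point is typical}, Fund. Math. \textbf{155} (1998), 215--235.

\bibitem{burguet} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. \textbf{235} (2024), 1019--1062.

\bibitem{bcs} J. Buzzi, S. Crovisier and O. Sarig, \emph{Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms}, arXiv:2201.03165.

\bibitem{del} A. Delplanque, \emph{Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps}, arXiv:2410.23021.

\bibitem{furst} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 405--422.

\bibitem{keller} G. Keller, \emph{Exponents, attractors and Hopf decompositions for interval maps}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 717--744.

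\bibitem{levin} G. Levin, \emph{Perturbations of weakly expanding critical orbits}, in: Frontiers in Complex Dynamics, Princeton Univ. Press, 2014; arXiv:1111.6270.

\bibitem{persson} T. Persson, \emph{Typical points and families of expanding interval mappings}, arXiv:1505.07211.

\bibitem{pesin} Ya. B. Pesin, \emph{Families of invariant manifolds corresponding to nonzero characteristic exponents}, Math. USSR-Izv. \textbf{10} (1976), 1261--1305.

\bibitem{ruelle} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. \textbf{9} (1978), 83--87.

\bibitem{schmeling} J. Schmeling, \emph{Symbolic dynamics for $\beta$-shifts and self-normal numbers}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 675--694.

\bibitem{s1} D. Schnellmann, \emph{Typical points for one-parameter families of piecewise expanding maps of the interval}, Discrete Contin. Dyn. Syst. \textbf{31} (2011), 877--911.

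\bibitem{s2} D. Schnellmann, \emph{Law of iterated logarithm and invariance principle for one-parameter families of interval maps}, Probab. Theory Related Fields \textbf{162} (2015), 365--409.

\bibitem{spitzer} F. Spitzer, \emph{A combinatorial lemma and its application to probability theory}, Trans. Amer. Math. Soc. \textbf{82} (1956), 323--339.

\bibitem{viana} M. Viana, \emph{Dynamics: a probabilistic and geometric perspective}, Doc. Math., Extra Vol. ICM 1998, I, 557--578.

\bibitem{williams} D. Williams, \emph{Probability with Martingales}, Cambridge Univ. Press, 1991.

\bibitem{yomdin} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
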